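\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\LIM}{LIM}
\def\OO{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\an{{\mathrm{an}}}
\let\epsilon\varepsilon
\let\phi\varphi

\begin{document}

\title[Serre's problem for Drinfeld spaces and polyannuli]
{Serre's problem for Drinfeld symmetric spaces\\ and non-archimedean polyannuli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all vector bundles on Drinfeld's symmetric space are trivial, in every dimension and over every complete coefficient field. The same holds for the complement of any compact family of hyperplanes, for closed polyannuli of arbitrary radii, and for all polytopal affinoid domains.
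\end{abstract}

\maketitle

\section{Introduction}

\subsection{\emph{The problem}}
By the theorem of Quillen \cite{Q} and Suslin \cite{Su1}, algebraic vector bundles on affine space are trivial. Let $K$ be a field, complete for a nontrivial non-archimedean absolute value. L\"utkebohmert \cite{Lu} proved the analytic counterpart for the closed unit polydisc:
\begin{equation}\label{tate}
\text{finite projective $K\langle t_1,\dots,t_n\rangle$-modules are free.}
\end{equation}

Two other families of spaces are basic in non-archimedean analysis. The \emph{closed polyannuli} $\{a_i\le|x_i|\le b_i\}$ are the domains of $p$-adic differential equations in several variables. The \emph{Drinfeld symmetric space} $\Omega^d$ is the complement in $\PP^{d,\an}_K$ of all hyperplanes defined over a given local field $F\subset K$.

\begin{problem}\label{prob}
Is every vector bundle on a closed polyannulus trivial? Is every vector bundle on $\Omega^d$ trivial?
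\end{problem}

The following was known.

\noindent$\bullet$ L\"utkebohmert \cite{Lu} treated the polyannulus all of whose radii equal $1$. Kedlaya \cite{Ke} proved \eqref{tate} for overconvergent series.

\noindent$\bullet$ Wang \cite[Corollary 1.17, Theorem 1.18]{W1} treated polyannuli of width zero, and deduced that a bundle on a polyannulus becomes trivial on subannuli of sufficiently small width. A relative version is in \cite{W2}. In \cite{W1} the lack of a Quillen--Suslin theorem for arbitrary polyannuli is pointed out and has to be circumvented.

\noindent$\bullet$ Junger \cite{J} proved that line bundles on $\Omega^d$, and on more general hyperplane complements, are trivial.

\noindent$\bullet$ Taylor \cite{T} proved that bundles of every rank on $\Omega^1$ are trivial. His argument uses that $\OO(\Omega^1)$ is a Pr\"ufer domain, and he notes that this is not available in higher dimensions.

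\noindent$\bullet$ One cannot simply invoke homotopy invariance. An example of Gerritzen shows that the Picard group of a smooth affinoid can change upon multiplication by a closed disc; see the introduction of \cite{KST}.

\subsection{\emph{Main results and their proofs}}
We answer both questions affirmatively. Let $\HH$ be a nonempty compact set of $K$-rational hyperplanes in $\PP^d$, for the valuation topology on the dual projective space. Put
$$
\Omega(\HH)=\PP^{d,\an}_K\setminus\bigcup_{H\in\HH}H^\an .
$$

\begin{theorem}\label{main}
Every vector bundle on $\Omega(\HH)$ is trivial. In particular, this holds for $\Omega^d$ and for the analytic torus $\mathbb G_m^{d,\an}$, for all $d$ and in every characteristic.
\end{theorem}

The complex analogue is false: $(\mathbb C^\times)^2$ carries nontrivial holomorphic line bundles.

Theorem \ref{main} rests on a result about two classes of affinoids, defined in Section \ref{domains}. \emph{Polytopal domains} are the preimages of polytopes under the map $x\mapsto(\log|x_i|)_i$, and they include all closed polyannuli. \emph{Linear domains} are closed polydiscs from which finitely many open tubes around hyperplanes have been removed.

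\begin{theorem}\label{aff}
Let $X$ be a polytopal or a linear domain. Then:
\begin{itemize}
\item[(a)] finite projective $\OO(X)$-modules are free;
\item[(b)] $\SL_r(\OO(X))$ is generated by elementary matrices for $r\ge3$;
\item[(c)] $\SL_r(A)$ is dense in $\SL_r(\OO(X))$ for every $r\ge2$ and every dense $K$-subalgebra $A\subset\OO(X)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{open}
Let $V\subset\RR^n$ be nonempty, open and convex, and let $Z\subset\mathbb G_m^{n,\an}$ be its preimage. Vector bundles on $Z$ are determined by their rank and determinant. If $K$ is spherically complete, they are all trivial.
\end{theorem}

The proofs do not shrink the domain until the bundle becomes trivial. Instead they \emph{enlarge} it. A bundle that is trivial on one boundary face extends across that face, and the face is simpler than the domain. Moving a module along a chain of polytopes, each obtained from its neighbor by one cut, is the combinatorial technique of Gubeladze's pyramidal descent \cite{Gu1}, \cite[\S3]{Gu2}. Here the cuts are admissible coverings, so they can also be used to fill in tubes around hyperplanes.

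Two further points make the induction work. First, radii may be perturbed. This turns the function ring of a product of circles into a field, and it turns the thinnest tube of an arrangement into a product. Second, to pass from affinoids to $\Omega(\HH)$ we need the approximation statement (c) also for $r=2$, where elementary matrices are not enough. We prove instead that every matrix of determinant $1$ on $X$ is pulled back from a polynomial matrix on an affine space.

\subsection{\emph{Future directions}}
We do not treat torsors under other reductive groups, or affinoid domains in singular toric varieties. Both look accessible by cuts, but the first needs a replacement for \eqref{tate}, and the second needs cuts along functions which are not regular.

\subsection{Organization of the paper.}
Section \ref{prelim} contains preliminaries. In Section \ref{descent} we prove the two descent statements, along cuts and along limits. Section \ref{generic} treats products of discs and annuli. Section \ref{poly} completes the proof of Theorem \ref{aff}. In Section \ref{units} we describe the units on linear domains. Theorems \ref{main} and \ref{open} are proved in Section \ref{stein}, together with some consequences.

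\subsection{Conventions.}
We use Berkovich spaces, so radii are arbitrary positive real numbers. The valuation ring of $K$ is $K^\circ$, its residue field is $k$, and $\pi\in K$ is a fixed element with $0<|\pi|<1$. Vector bundles have finite rank. $E_r(B)$ is the group generated by the elementary $r\times r$ matrices over a ring $B$.

\section{Domains, cuts, and matrices}\label{prelim}

\subsection{\emph{Affinoids}}\label{domains}
All our affinoids are affinoid domains in analytic affine spaces, and may be empty. They are reduced, so the supremum norm $|\cdot|=|\cdot|_X$ is complete and defines the topology of $\OO(X)$ \cite[Proposition 2.1.4]{Be1}. The norm of a matrix is the maximum of the norms of its entries. By the theorems of Tate and Kiehl, functions and vector bundles glue along finite affinoid coverings, and vector bundles on $X$ are the same as finite projective $\OO(X)$-modules \cite[\S2.2]{Be1}, \cite[\S1.2]{Be2}.

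A \emph{box} is a finite product of discs $\{|t|\le b\}$, circles $\{|t|=b\}$, and annuli $\{a\le|t|\le b\}$ with $0<a<b$.

A \emph{polytope} is a bounded subset $P\subset\RR^n$ defined by finitely many inequalities $\langle u,p\rangle\le c$ with $u\in\ZZ^n$ and $c\in\RR$. Its \emph{polytopal domain} is
$$
X_P=\{x\in\mathbb G_m^{n,\an}:(\log|x_1|,\dots,\log|x_n|)\in P\}.
$$
Laurent polynomials are dense in $\OO(X_P)$.

A \emph{linear domain} is an affinoid of the form
\begin{equation}\label{linear}
X=\{|t_i|\le\rho_i\ (1\le i\le n),\quad|\ell_j|\ge\epsilon_j\ (1\le j\le N)\},
\end{equation}
where the $\ell_j\in K[t_1,\dots,t_n]$ have degree at most $1$ and $\rho_i,\epsilon_j>0$. The algebra generated by the $t_i$ and the $1/\ell_j$ is dense in $\OO(X)$.

\subsection{\emph{Cuts}}\label{cuts}
An affinoid $W$, a function $f\in\OO(W)$ and a number $\eta>0$ define a \emph{cut}
$$
W^\le=\{|f|\le\eta\},\qquad W^\ge=\{|f|\ge\eta\},\qquad W^==\{|f|=\eta\}.
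$$
The image of $\OO(W^\ge)$ is dense in $\OO(W^=)$, and the sequence
$$
0\to\OO(W)\to\OO(W^\le)\oplus\OO(W^\ge)\to\OO(W^=)\to0
$$
is exact. By the open mapping theorem there is a \emph{splitting constant} $C\ge1$: every $\phi\in\OO(W^=)$ is a sum $\phi_\le+\phi_\ge$ of functions on the two sides, each of norm at most $C|\phi|$. We recall Cartan's lemma with the bounds that we need.

\begin{lemma}\label{cartan}
Let $h$ be an $r\times r$ matrix over $\OO(W^=)$ with $|h-1|<C^{-2}$. Then $h=h_\le h_\ge$ for matrices on the two sides whose distance from $1$ is less than $1$. If $\det h=1$, both factors can be chosen of determinant $1$. The same is true with the factors in the opposite order.
\end{lemma}

\begin{proof}
Split $h-1=\phi_\le+\phi_\ge$, and put $h'=(1+\phi_\le)^{-1}h(1+\phi_\ge)^{-1}$. Then $|h'-1|\le C^2|h-1|^2$. Iterating gives two convergent products $h_\le$ and $h_\ge$. If $\det h=1$, then $\det h_\le$ and $(\det h_\ge)^{-1}$ glue to a function $\delta$ on $W$ with $|\delta-1|<1$. Move the matrix $\diag(\delta,1,\dots,1)$ from the first factor to the second. The opposite order is symmetric.
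\end{proof}

\subsection{\emph{Matrices pulled back from affine space}}
For a commutative $K$-algebra $B$ put
$$
\Gamma_r(B)=\{\gamma(b_1,\dots,b_m):m\ge0,\ \gamma\in\SL_r(K[T_1,\dots,T_m]),\ b_i\in B\}.
$$
Using disjoint sets of variables for two factors, one sees that $\Gamma_r(B)$ is a subgroup of $\SL_r(B)$. It is functorial in $B$ and contains $E_r(B)$.

We will use two theorems of Suslin \cite{Su2}:
\begin{itemize}
\item[(S1)] If $\kappa$ is a field and $r\ge3$, then $\SL_r(\kappa[T_1,\dots,T_m])=E_r(\kappa[T_1,\dots,T_m])$.
\item[(S2)] If $D$ is noetherian and $r\ge\max(3,\dim D+2)$, then $E_r(D[T_1,\dots,T_m])$ acts transitively on unimodular rows of length $r$.
\end{itemize}

\begin{lemma}\label{gamma}
Let $X$ be an affinoid and $B=\OO(X)$.
\begin{itemize}
\item[(a)] If $h\in\SL_r(B)$ and $|h-1|<1$, then $h\in E_r(B)$.
\item[(b)] If $r\ge3$, then $\Gamma_r(B)=E_r(B)$.
\item[(c)] If $A\to B$ is a $K$-algebra map with dense image, then the image of $\Gamma_r(A)$ is dense in $\Gamma_r(B)$.
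\end{itemize}
\end{lemma}

\begin{proof}
For (a), Gaussian elimination reduces $h$ to a diagonal matrix of determinant $1$, which lies in $E_r(B)$ by Whitehead's lemma. Part (b) follows from (S1). For (c), keep $\gamma$ and approximate the $b_i$.
\end{proof}

\section{Descent along cuts and limits}\label{descent}

\begin{definition}
An affinoid $X$ has the \emph{Serre property} if all finite projective $\OO(X)$-modules are free and $\SL_r(\OO(X))=\Gamma_r(\OO(X))$ for all $r$.
\end{definition}

The empty affinoid has this property, and a nonempty affinoid having it is connected. By Lemma \ref{gamma}, Theorem \ref{aff} follows once we know that polytopal and linear domains have the Serre property.

\subsection{\emph{Cuts}}

\begin{proposition}\label{cut}
If $W$ and $W^=$ have the Serre property, then so do $W^\le$ and $W^\ge$.
\end{proposition}

\begin{proof}
A vector bundle on one side of the cut is trivial on $W^=$. Hence it can be glued to a trivial bundle on the other side. The resulting bundle on $W$ is trivial, and so is the original one.

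Now let $g$ be a matrix of determinant $1$ on one of the two sides. Its restriction to $W^=$ lies in $\Gamma_r(\OO(W^=))$. By Lemma \ref{gamma}(c) we can choose $e\in\Gamma_r(\OO(W^\ge))$ so that $ge^{-1}$ is as close to $1$ on $W^=$ as Lemma \ref{cartan} requires.

If $g$ lives on $W^\ge$, write $ge^{-1}=h_\ge h_\le$. The matrices $h_\ge^{-1}ge^{-1}$ and $h_\le$ glue to some $g'\in\SL_r(\OO(W))$, and $g=h_\ge g'e$.

If $g$ lives on $W^\le$, write $ge^{-1}=h_\le h_\ge$. The matrices $h_\le^{-1}g$ and $h_\ge e$ glue to some $g'\in\SL_r(\OO(W))$, and $g=h_\le g'$.

In both cases every factor of $g$ lies in $\Gamma_r$, by the hypothesis on $W$ and Lemma \ref{gamma}(a).
\end{proof}

\subsection{\emph{Limits}}
We say that an affinoid $X$ is the \emph{limit} of affinoids $X_1\supset X_2\supset\cdots$ if $X=\bigcap X_j$ and the image of $\OO(X_1)$ is dense in $\OO(X)$. By compactness,
\begin{equation}\label{norms}
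|f|_X=\lim_j|f|_{X_j}\qquad(f\in\OO(X_1)).
\end{equation}

\begin{proposition}\label{limit}
A limit of affinoids with the Serre property has the Serre property.
\end{proposition}

\begin{proof}
Let $e$ be an idempotent matrix over $\OO(X)$, and fix $c>\max(1,|e|)$. Choose a matrix $a$ over $\OO(X_1)$ with $|a-e|_X<c^{-4}$. Then $|a|<c$ and $|a^2-a|<c^{-3}$ on $X$, and by \eqref{norms} also on some $X_j$. For $a'=3a^2-2a^3$ we have
$$
a'-a=(a^2-a)(1-2a),\qquad a'^2-a'=(a^2-a)^2(4a^2-4a-3).
$$
So the iteration $a\mapsto a'$ converges on $X_j$ to an idempotent $e'$ with $|e'-e|_X<c^{-2}$. The matrix $u=1+(2e-1)(e'-e)$ is invertible on $X$ and satisfies $eu=ue'$. Thus the image of $e$ is obtained by base change from a projective $\OO(X_j)$-module, and is free.

Let $g\in\SL_r(\OO(X))$. Choose $a$ over $\OO(X_1)$ with $|ag^{-1}-1|_X<1$. Then $|\det a-1|<1$ on some $X_j$. Dividing the first row of $a$ by $\det a$ gives $g'\in\SL_r(\OO(X_j))$ with $|g'g^{-1}-1|_X<1$. By Lemma \ref{gamma}(a), $g\in\Gamma_r(\OO(X))$.
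\end{proof}

\section{Generic radii}\label{generic}

\subsection{\emph{A lifting lemma}}
In this section $t$ denotes a tuple of variables $(t_1,\dots,t_m)$.

\begin{lemma}\label{lift}
The map $\SL_r(K^\circ[t])\to\SL_r(k[t])$ is surjective.
\end{lemma}

\begin{proof}
We may assume $r\ge2$. A given matrix $\bar g$ has coefficients in a finitely generated subfield $k_0\subset k$. Choose a separating transcendence basis $s$ of $k_0$ over its prime field, and a primitive element for the remaining finite separable extension. Let $R_0$ be the localization of $\ZZ[s]$ at the kernel of $\ZZ[s]\to k_0$. Let $R=R_0[x]/(\psi)$, where $\psi$ is a monic lift of the minimal polynomial of the primitive element. Then $R$ is a field or a discrete valuation ring, with residue field $k_0$. Lifting $s$ and applying Hensel's lemma gives a homomorphism $R\to K^\circ$ which induces $k_0\subset k$. It is enough to lift $\bar g$ to $R[t]$, and we may assume that $R$ is not a field.

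By (S1), $\diag(\bar g,1)$ lifts to some $e\in E_{r+1}(R[t])$. The last row $v$ of $e$ is congruent to $v_0=(0,\dots,0,1)$ modulo the maximal ideal of $R$. The ring $D=R\times_{k_0}R$ is noetherian of dimension $1$. The pair $(v,v_0)$ is a unimodular row over $D[t]$: if $v\cdot w=1$, pair it with $w$ and $(w_1,\dots,w_r,1)$. By (S2) there are congruent matrices $\sigma_1,\sigma_2\in\SL_{r+1}(R[t])$ with $v\sigma_1=v_0=v_0\sigma_2$. The matrix $e\sigma_1\sigma_2^{-1}$ has last row $v_0$ and reduces to $\diag(\bar g,1)$. Its upper left block is the required lift.
\end{proof}

\subsection{\emph{Circles with independent radii}}
Call $\rho_1,\dots,\rho_a>0$ \emph{independent} if $\rho^u\notin|K^\times|$ for every nonzero $u\in\ZZ^a$. Let $L$ be the ring of functions on the product of the circles $|y_i|=\rho_i$, for independent $\rho_i$. Every nonzero element of $L$ has exactly one term of maximal norm, so it is invertible. Thus $L$ is a complete valued field, as in \cite[\S2.1]{Be1}. It has residue field $k$, and it contains $K(y)=K(y_1,\dots,y_a)$ as a dense subfield.

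\begin{proposition}\label{base}
A product of circles with independent radii and of unit discs has the Serre property.
\end{proposition}

\begin{proof}
Its ring of functions is the Tate algebra $B=L\langle t\rangle$, so projective modules are free by \eqref{tate}. Let $g\in\SL_r(B)$.

\smallskip\noindent\emph{Step 1.} Let $R$ be the valuation ring of $K(y)$. Then $R[t][1/\pi]=K(y)[t]$, and the $\pi$-adic completion of $R[t]$ is $L^\circ\langle t\rangle$. By the Beauville--Laszlo theorem \cite{BL}, the free modules of rank $r$ over these two rings glue along $g$ to a finite projective $R[t]$-module. Finite projective modules over a polynomial ring over a valuation ring are free \cite{LS}. Hence
$$
g=g_1g_2,\qquad g_1\in\GL_r(K(y)[t]),\quad g_2\in\GL_r(L^\circ\langle t\rangle).
$$
The element $\det g_1=(\det g_2)^{-1}$ of $K(y)$ has absolute value $1$. After moving a diagonal matrix over $R$ from one factor to the other, both have determinant $1$.

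\smallskip\noindent\emph{Step 2.} By Lemma \ref{lift} there is $\gamma\in\SL_r(K^\circ[t])$ with the same reduction as $g_2$. Then $|g_2\gamma^{-1}-1|<1$, so $g_2\in\Gamma_r(B)$ by Lemma \ref{gamma}(a).

\smallskip\noindent\emph{Step 3.} For $g_1$ we clear denominators by a dilation, as in Quillen's patching argument \cite{Q}. Since $g_1(0)\in\SL_r(K(y))=E_r(K(y))$, we may assume $g_1(0)=1$. Let $f\in K[y]$ be a common denominator of the coefficients of $g_1$. Then $\gamma'(y,t)=g_1(ft)$ lies in $\SL_r(K[y,t])$, and $g_1=\gamma'(y,t/f)$. As $1/f\in L$, this shows $g_1\in\Gamma_r(B)$.
\end{proof}

\subsection{\emph{Boxes}}

\begin{proposition}\label{box}
Every box has the Serre property.
\end{proposition}

\begin{proof}
A given idempotent or invertible matrix of Laurent series has countably many coefficients. So it is defined over the completion of a countable subfield of $K$ containing $\pi$. We may therefore assume that $|K^\times|$ is countable.

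Call a box \emph{generic} if its radii are independent, once we omit the radii of those discs whose radius lies in $|K^\times|$. Every box is a limit of generic ones. To see this, enlarge the discs slightly, thicken the circles and annuli to slightly larger annuli, and choose the new radii one at a time, avoiding countable sets. By Proposition \ref{limit} it suffices to treat a generic box $X$.

We use induction on the \emph{weight} of $X$, which is twice the number of annuli plus the number of discs with radius outside $|K^\times|$. In weight zero, rescale the discs and apply Proposition \ref{base}.

Suppose $X$ has a factor $\{a\le|x|\le b\}$. Let $W$ be obtained by replacing it with the disc $\{|x|\le b\}$, and cut $W$ along $|x|=a$. Then $X=W^\ge$.

Suppose instead that $X$ has a factor $\{|x|\le b\}$ with $b\notin|K^\times|$. Let $W$ be obtained by enlarging this disc to a radius in $|K^\times|$, and cut $W$ along $|x|=b$. Then $X=W^\le$.

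In both cases $W$ and $W^=$ are generic boxes of smaller weight, and Proposition \ref{cut} applies.
\end{proof}

\section{Polytopes and hyperplanes}\label{poly}

\subsection{\emph{Polytopal domains}}

\begin{proposition}\label{polytope}
Every polytopal domain $X_P$ has the Serre property.
\end{proposition}

\begin{proof}
We use induction on $d=\dim P$, the empty polytope being trivial. The affine hull of $P$ is parallel to a rational subspace. After a monomial change of coordinates it equals $\RR^d\times\{p\}$. Choose a product of intervals $P_0\subset\RR^d\times\{p\}$ containing $P$. Then $X_{P_0}$ is a box.

Write $P=P_0\cap\bigcap_{j=1}^s\{\langle u_j,\cdot\rangle\le c_j\}$. We may assume that no $u_j$ is constant on $\RR^d\times\{p\}$. Let $P_j$ be the part of $P_0$ satisfying the first $j$ inequalities. Cut $W=X_{P_{j-1}}$ along $|x^{u_j}|=e^{c_j}$. Then $W^\le=X_{P_j}$, while $W^=$ is the domain of a polytope of dimension less than $d$. By Proposition \ref{cut}, the Serre property passes from $X_{P_{j-1}}$ to $X_{P_j}$. It holds for $X_{P_0}$ by Proposition \ref{box}.
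\end{proof}

\subsection{\emph{The thinnest tube}}\label{tube}
Let $X$ be a nonempty linear domain as in \eqref{linear}. For $\ell=a_0+\sum a_it_i$ put $w(\ell)=\max_{i\ge1}|a_i|\rho_i$. If $|a_0|>w(\ell)$ or $w(\ell)=0$, then $|\ell|$ is constant on the polydisc. An inequality involving such an $\ell$ is \emph{inessential} and can be omitted. For every other inequality put
$$
\delta_j=\epsilon_j/w(\ell_j).
$$
We have $\delta_j\le1$ because $X$ is nonempty.

Call the presentation \eqref{linear} \emph{separated} if $N\ge1$, no inequality is inessential, $\delta_N<1$, and $\delta_N<\delta_j$ for all $j<N$. Suppose that $N\geq1$ and no inequality is inessential. Renumber so that $\delta_N$ is minimal, and decrease $\epsilon_N$ slightly. This shows that $X$ is a limit of separated domains with the same $\rho_i$ and $\ell_j$.

Now assume that $X$ is separated. Number the variables so that $w(\ell_N)=|a_n|\rho_n$, where $a_n$ is the coefficient of $t_n$ in $\ell_N$. The change of coordinates replacing $t_n$ by $\ell_N/a_n$ preserves the polydisc and the numbers $w(\ell_j)$. So, after rescaling $\ell_N$ and $\epsilon_N$, we may assume
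$$
\ell_N=t_n,\qquad\epsilon_N=\delta_N\rho_n.
$$
Introduce the following notation:
\begin{itemize}
\item $W$ is the linear domain obtained by deleting the last inequality;
\item $\ell_j^0=\ell_j(t_1,\dots,t_{n-1},0)$ for $j<N$;
\item $Y=\{|t_i|\le\rho_i\ (i<n),\ |\ell_j^0|\ge\epsilon_j\ (j<N)\}$, a linear domain in $n-1$ variables;
\item $\theta=\max_{j<N}\delta_N/\delta_j<1$, with $\theta=0$ if $N=1$.
\end{itemize}
On the part of the polydisc where $|t_n|\le\epsilon_N$ we have
\begin{equation}\label{close}
|\ell_j-\ell_j^0|\le\delta_Nw(\ell_j)\le\theta\epsilon_j\qquad(j<N).
\end{equation}
There, the conditions $|\ell_j|\ge\epsilon_j$ and $|\ell_j^0|\ge\epsilon_j$ are therefore equivalent. So the cut of $W$ along $|t_n|=\epsilon_N$ has the form
\begin{equation}\label{product}
W^\ge=X,\qquad W^\le=Y\times\{|t_n|\le\epsilon_N\},\qquad W^==Y\times\{|t_n|=\epsilon_N\}.
\end{equation}

\subsection{\emph{Linear domains}}

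\begin{proposition}\label{lin}
If $X$ is a linear domain and $S$ is a finite product of circles, then $X\times S$ has the Serre property.
\end{proposition}

\begin{proof}
We use induction on $N$, for all $n$ and all $S$ at once. If $N=0$, then $X\times S$ is a box. Let $N\geq1$. By the induction hypothesis and Proposition \ref{limit} we may assume that $X$ is nonempty and separated. Multiply the cut \eqref{product} by $S$. Both $W$ and $Y$ are defined by $N-1$ inequalities. Hence $W\times S$ and $W^=\times S=Y\times(\text{circle}\times S)$ have the Serre property. Apply Proposition \ref{cut}.
\end{proof}

Propositions \ref{polytope} and \ref{lin}, with Lemma \ref{gamma}, prove Theorem \ref{aff}.

\section{Units on linear domains}\label{units}

This section is needed only for line bundles. Closely related descriptions of functions and units are due to Junger \cite{J}. We include a proof because we allow every $K$.

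Let $X$ be as in \eqref{linear}. Every function on $X$ is represented by a series
$$
\sum_{\alpha,\beta\ge0}c_{\alpha\beta}\,t^\alpha\ell^{-\beta},\qquad
|c_{\alpha\beta}|\rho^\alpha\epsilon^{-\beta}\to0 .
$$
The \emph{size} of the series is $\max|c_{\alpha\beta}|\rho^\alpha\epsilon^{-\beta}$. Let $\|f\|$ be the infimum of the sizes of the series representing $f$. This is a complete norm defining the topology of $\OO(X)$, and $|f|\le\|f\|$. It is not affected by the coordinate changes of Section \ref{tube}. A \emph{monomial} is a function $c\prod\ell_j^{n_j}$ with $c\in K^\times$ and $n_j\in\ZZ$.

\begin{proposition}\label{unit}
Let $X$ be a nonempty linear domain.
\begin{itemize}
\item[(a)] $\|f\|=|f|$ for all $f\in\OO(X)$.
\item[(b)] Every unit on $X$ is a monomial times a function $1+f$ with $|f|<1$.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $N$. For a polydisc both statements are standard.

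\smallskip\noindent\emph{Step 1.} Omitting an inequality that does not change $X$ can only increase $\|\cdot\|$. So we may assume that no inequality is inessential. Then $X$ is a limit of separated domains $X_j$, and both statements pass to this limit. For (a), we have $\|f\|_X\le\|f\|_{X_j}=|f|_{X_j}$ on a dense set of functions, and \eqref{norms} applies. For (b), the proof of Proposition \ref{limit} shows that a unit on $X$ differs from a unit on some $X_j$ by a factor at distance less than $1$ from $1$.

Thus we may assume that $X$ is separated, and use \eqref{product}. If $Y$ is empty, then $X=W$ and we are done. So let $Y$ be nonempty.

\smallskip\noindent\emph{Step 2.} Fix $C>1$ with $\theta C<1$. We claim that every $\phi\in\OO(W^=)$ splits as
\begin{equation}\label{split}
\phi=\phi_\le+\phi_\ge,\qquad|\phi_\le|\le|\phi|,\qquad\|\phi_\ge\|\le C|\phi|.
\end{equation}
Write $\phi=\sum_{\nu\in\ZZ}\phi_\nu t_n^\nu$ with $\phi_\nu\in\OO(Y)$, so that $|\phi|=\max|\phi_\nu|\epsilon_N^\nu$. By (a) for $Y$, the function $\phi_\nu$ is represented by a series of size at most $C|\phi_\nu|$. Replace each $\ell_j^0$ by $\ell_j$ in this series. We obtain a function $\Phi_\nu$ on $W$, and \eqref{close} gives $|\Phi_\nu-\phi_\nu|\le\theta C|\phi_\nu|$ on $W^=$. Put
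$$
\phi^+=\sum_{\nu\ge0}\phi_\nu t_n^\nu\in\OO(W^\le),\qquad
\phi^-=\sum_{\nu<0}\Phi_\nu t_n^\nu\in\OO(X).
$$
Then $|\phi^+|\le|\phi|$, $\|\phi^-\|\le C|\phi|$, and $|\phi-\phi^+-\phi^-|\le\theta C|\phi|$. Repeating the construction for the remainder and summing proves \eqref{split}.

\smallskip\noindent\emph{Step 3.} Let $f\in\OO(X)$, and apply \eqref{split} to $\phi=f|_{W^=}$. The functions $f-\phi_\ge$ and $\phi_\le$ glue to a function on $W$ of supremum norm at most $C|f|$. By (a) for $W$ we get $\|f-\phi_\ge\|\le C|f|$, and so $\|f\|\le C|f|$. Letting $C$ tend to $1$ proves (a).

\smallskip\noindent\emph{Step 4.} Let $g$ be a unit on $X$, and write $g=\sum g_\nu t_n^\nu$ on $W^=$. Over each point of $Y$ this is a unit on a circle, so it has exactly one dominant term. The index $\nu$ of that term is locally constant on $Y$, hence constant, since $Y$ is connected by Proposition \ref{lin}. So $g_\nu$ is a unit, and $|g/(g_\nu t_n^\nu)-1|<1$ on $W^=$.

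By (b) for $Y$ and by \eqref{close}, there is a monomial $\mu$ on $X$ with $|g/\mu-1|<1$ on $W^=$. By \eqref{split}, every $C>1$ is a splitting constant for our cut. Lemma \ref{cartan} therefore gives $g/\mu=h_\le h_\ge$ on $W^=$, with both factors at distance less than $1$ from $1$. Then $g/(\mu h_\ge)$ and $h_\le$ glue to a unit on $W$, and (b) for $W$ finishes the proof.
\end{proof}

\begin{corollary}\label{schwarz}
For every unit $g$ on a nonempty linear domain $X$ there is a monomial $\mu$ such that, for all $0<\lambda<1$,
$$
|g/\mu-1|\le\lambda\quad\text{on}\quad
\{|t_i|\le\lambda\rho_i,\ |\ell_j|\ge\epsilon_j/\lambda\}.
$$
\end{corollary}

\begin{proof}
Write $g=\mu_0(1+f)$, where $\mu_0$ is a monomial and $f$ is represented by a series of size less than $1$. If $c$ is the constant term of that series, take $\mu=(1+c)\mu_0$. On the smaller domain every other term has norm at most $\lambda$.
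\end{proof}

\section{Non-compact spaces}\label{stein}

\subsection{\emph{Reduction to the determinant}}

\begin{lemma}\label{det}
Let $Z$ be the union of nonempty affinoids $X_1\subset X_2\subset\cdots$ whose interiors cover $Z$. Assume that each $X_m$ has the Serre property, and that $\OO(X_{m+1})$ has dense image in $\OO(X_m)$. Then two vector bundles on $Z$ with the same rank and isomorphic determinants are isomorphic.
\end{lemma}

\begin{proof}
Let $\mathcal E,\mathcal E'$ be such bundles, of rank $r\ge1$, and fix an isomorphism $\alpha\colon\det\mathcal E\to\det\mathcal E'$. Both bundles are trivial on $X_m$. So there are isomorphisms $\phi_m\colon\mathcal E|_{X_m}\to\mathcal E'|_{X_m}$ with determinant $\alpha$. Fix Banach norms on the modules $\operatorname{Hom}(\mathcal E|_{X_j},\mathcal E'|_{X_j})$.

In a trivialization of $\mathcal E'$ on $X_{m+1}$, the automorphism $\phi_m\phi_{m+1}^{-1}$ is an element of $\SL_r(\OO(X_m))$. By Lemma \ref{gamma}(c) it can be approximated by elements of $\SL_r(\OO(X_{m+1}))$. Modifying $\phi_2,\phi_3,\dots$ in turn by such elements, we arrange that $\phi_{m+1}-\phi_m$ has norm less than $2^{-m}$ on $X_j$ for all $j\le m$. The $\phi_m$ then converge to a homomorphism $\mathcal E\to\mathcal E'$. Its determinant is $\alpha$, so it is an isomorphism.
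\end{proof}

\subsection{\emph{Proof of Theorem \ref{main}}}
Take one hyperplane of $\HH$ as the hyperplane at infinity. For $H\in\HH$ let $\ell_H(t_1,\dots,t_d)$ be an affine equation of $H$, scaled so that its largest coefficient has absolute value $1$. For the hyperplane at infinity this is a constant. Put
$$
X_m=\{|t_i|\le|\pi|^{-m}\text{ for all }i,\quad|\ell_H|\ge|\pi|^m\text{ for all }H\in\HH\}.
$$
Two equations whose coefficients differ by less than $|\pi|^{2m}$ impose the same condition on this polydisc. By compactness of $\HH$, finitely many conditions suffice, so $X_m$ is a linear domain. It contains the Gauss point of the unit polydisc, and it lies in the interior of $X_{m+1}$.

At a point $x\in\Omega(\HH)$ the function $H\mapsto|\ell_H(x)|$ is continuous and positive, hence bounded below. Thus $\Omega(\HH)=\bigcup X_m$. The functions $t_i$ and $1/\ell_H$ are defined on all of $\Omega(\HH)$ and generate a dense subalgebra of each $\OO(X_m)$. By Proposition \ref{lin} and Lemma \ref{det}, it remains to show that a line bundle $\mathcal L$ on $\Omega(\HH)$ is trivial.

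Choose trivializations $\phi_m\colon\mathcal L|_{X_m}\to\OO$, and write $\phi_m=u_m\phi_{m+1}$ on $X_m$. Monomials are units on $\Omega(\HH)$. By Corollary \ref{schwarz} we can multiply $\phi_2,\phi_3,\dots$ in turn by monomials so that
$$
|u_m-1|_{X_j}\le|\pi|^{m-j}\qquad(j<m).
$$
Then the $\phi_m$ converge on each $X_j$ to a trivialization of $\mathcal L$.\qed

\subsection{\emph{Proof of Theorem \ref{open}}}
Exhaust $V$ by $n$-dimensional polytopes $P_0,P_1,\dots$ with $P_m$ in the interior of $P_{m+1}$, and put $X_m=X_{P_m}$. The first assertion follows from Proposition \ref{polytope} and Lemma \ref{det}.

Let $K$ be spherically complete, and let $\mathcal L$ be a line bundle on $Z$. For $m\ge1$ choose trivializations $\phi_m$ on $X_m$, and write $\phi_m=u_m\phi_{m+1}$. A unit on $X_m$ has exactly one dominant term at each point of $P_m$, because the lexicographically extreme dominant terms of a product are the products of those of its factors. This term is the same at all points, since $P_m$ is connected. So we can multiply $\phi_2,\phi_3,\dots$ in turn by terms $cx^u$ to achieve the following for all $m$:
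$$
|u_m-1|_{X_m}<1,\qquad u_1\cdots u_m\text{ has constant term }1.
$$
For $N\ge m$ put $f_{m,N}=u_m\cdots u_N\in\OO(X_m)$. Every term of this Laurent series has norm at most $1$ on $X_m$.

By Ingleton's Hahn--Banach theorem \cite{I}, the limit functional on convergent sequences in $K$ extends to a linear functional $\LIM$ of norm $1$ on bounded sequences. Define $f_m=\LIM_Nf_{m,N}$ coefficientwise. Its terms again have norm at most $1$ on $X_m$. Since $P_{m-1}$ lies in the interior of $P_m$, the series $f_m$ converges on $X_{m-1}$, and its nonconstant terms have norm less than $1$ there. Each coefficient of $u_mf_{m+1,N}$ is a sum which converges uniformly in $N$. Therefore the relation $f_{m,N}=u_mf_{m+1,N}$ gives
$$
f_m=u_mf_{m+1}.
$$

The constant term of $f_1$ is $1$, so $|f_1-1|_{X_0}<1$. The last relation gives $|f_m-1|_{X_0}<1$ for all $m$. Hence the constant term of $f_m$ has absolute value $1$, and $f_m$ is a unit on $X_{m-1}$. The trivializations $f_m^{-1}\phi_m$ on the $X_{m-1}$ are compatible, so $\mathcal L$ is trivial.\qed

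\subsection{\emph{Consequences}}

\begin{corollary}
Let $\Omega=\Omega(\HH)$.
\begin{itemize}
\item[(a)] If $\Sigma\to\Omega$ is finite and flat, then $\OO(\Sigma)$ is a free $\OO(\Omega)$-module of finite rank.
\item[(b)] If a group $G$ acts freely and properly discontinuously on $\Omega$, then isomorphism classes of rank $r$ vector bundles on $\Omega/G$ correspond bijectively to $H^1(G,\GL_r(\OO(\Omega)))$.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), apply Theorem \ref{main} to the direct image of $\OO_\Sigma$. For (b), a bundle on $\Omega/G$ is a $G$-equivariant bundle on $\Omega$. By Theorem \ref{main} this is a $G$-equivariant structure on $\OO^r$, that is, a cocycle.
\end{proof}

Part (a) applies to the coverings in the Drinfeld tower. Part (b) says that all vector bundles on varieties uniformized by $\Omega^d$, and on abelian varieties with split totally degenerate reduction, are given by factors of automorphy.

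\begin{corollary}
If $K$ is spherically complete, then finite projective modules over the Robba ring in $n$ variables
$$
\varinjlim_{a\to1}\OO(\{a<|x_i|<1,\ 1\le i\le n\})
$$
are free.
\end{corollary}

\begin{proof}
An idempotent matrix is defined on one of these open polyannuli. Its image is a trivial vector bundle by Theorem \ref{open}. Take global sections.
\end{proof}

\begin{corollary}
Over any field $\kappa$, algebraic vector bundles on the complement of finitely many affine hyperplanes are trivial.
\end{corollary}

\begin{proof}
Let $A$ be the coordinate ring, and let $M$ be a finite projective $A$-module. For $K=\kappa((\pi))$, the ring $A((\pi))$ is the ring of functions on a linear domain with all $\rho_i=\epsilon_j=1$. So $M\otimes_AA((\pi))$ is free by Theorem \ref{aff}.

By \cite{BL} we can glue $M[\pi^{\pm1}]$ and a free $A[[\pi]]$-module to a finite projective $A[\pi]$-module $Q$. It extends to a vector bundle on $\PP^1_A$, by gluing with $M[\pi^{-1}]$. Hence $Q$ is extended from $A$, by the theorem of Horrocks and Quillen \cite{Q}. Therefore $M\cong Q/(\pi-1)Q\cong Q/\pi Q$, which is free.
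\end{proof}

\end{document}
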